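\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{problem}[prop]{Problem}
\newtheorem{known}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\DC}{\mathrm{DC}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Destruction of ac spectrum by a second frequency]
{On the destruction of absolutely continuous spectrum by a second frequency}
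\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A small analytic quasiperiodic potential with one frequency has absolutely continuous spectrum, whatever the frequency. We show that with two or more frequencies the opposite behavior is topologically typical. For an open and dense set of pairs formed by a frequency vector and an analytic sampling function, the Lyapunov exponent is bounded away from zero on the whole real line. For a generic pair it is positive at all energies and all non-zero couplings. We also show that the one-frequency sampling functions are the only analytic ones whose absolutely continuous spectrum is stable under changes of the frequency and the coupling. The proofs rest on slow deformation of periodic potentials.
\end{abstract}


\maketitle

\section{Introduction}

The subject of this paper is the quasiperiodic Schr\"odinger operator $H=H[\alpha,v,x]$ on $\ell^2(\Z)$,
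\be
(H\psi)_n=\psi_{n+1}+\psi_{n-1}+v(x+n\alpha)\psi_n,
\ee
where $\alpha,x\in\T^d=\R^d/\Z^d$ and $v:\T^d\to\R$ is real analytic. We call $\alpha$ \emph{non-resonant} if $k\cdot\alpha\notin\Z$ for all $k\in\Z^d\setminus\{0\}$. Let $L(E,\alpha,v)$ be the Lyapunov exponent at energy $E$, averaged over $x$. For non-resonant $\alpha$ and every $x$, the set $\{E:L(E,\alpha,v)=0\}$ is an essential support of the absolutely continuous (ac) spectrum (Ishii--Pastur, Kotani, Last--Simon; see \cite{DF,LS}).

Avila \cite{A15} proved that ac spectrum does not force a potential to be almost periodic, and so disproved the Kotani--Last Conjecture. We look at the other side of the relation between the two properties: which quasiperiodic potentials have ac spectrum in a robust way?

The basic source of ac spectrum is weak coupling. If $\alpha$ is Diophantine and $|\lambda|$ is small, then $\lambda v$ has ac spectrum, and its Lyapunov exponent vanishes on the spectrum \cite{DS,E}. Here the threshold for $\lambda$ depends on $\alpha$. For $d=1$ this dependence is an artifact of the method. Bourgain and Jitomirskaya \cite{BJ} removed it for Diophantine frequencies, and Avila, Fayad and Krikorian \cite{AFK} proved that a small analytic $v$ has ac spectrum for \emph{every} frequency. (See \cite{AF} for finite regularity.)

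Much less is known for $d\geq2$; see \cite[Section 5]{FK}. Bourgain \cite{B02} found that with two frequencies, and at any coupling, a piece of point spectrum may appear near the edge of the spectrum. This leaves two questions about the spectrum as a whole.

\begin{problem}\label{p1}
With several frequencies, does weak coupling guarantee at least some ac spectrum, independently of the frequency?
\end{problem}

\begin{problem}\label{p2}
Can the Lyapunov exponent be positive on the entire spectrum at arbitrarily weak coupling?
\end{problem}

We show that the answer to Problem \ref{p1} is no, and that the behavior in Problem \ref{p2} is in fact the typical one in the topological sense. For $h>0$, let $\cA_h$ be the Banach space of real functions on $\T^d$ that extend continuously to $\{|\Im z|\leq h\}$ and holomorphically to its interior, with the supremum norm $\|\cdot\|_h$.

\begin{thm}\label{generic}
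Let $d\geq2$, $h>0$, and let $K\subset\R\setminus\{0\}$ be compact. There is an open and dense set $\cU\subset\T^d\times\cA_h$ such that
\[
\inf_{\lambda\in K}\ \inf_{E\in\R}L(E,\alpha,\lambda v)>0\qquad\text{for every }(\alpha,v)\in\cU.
\]
Moreover, every $v$ in a residual subset of $\cA_h$ has the following properties.
\begin{enumerate}
\item For each $\lambda\neq0$, we have $\inf_E L(E,\alpha,\lambda v)>0$ for an open and dense set of $\alpha$.
\item For a residual set of $\alpha$, we have $\inf_E L(E,\alpha,\lambda v)>0$ for all $\lambda\neq0$.
\end{enumerate}
\end{thm}

Thus a generic operator with several frequencies has no metal--insulator transition, either in the energy or in the coupling. The same phenomenon occurs in the simplest explicit model.

\begin{thm}\label{cosines}
Let $v(x)=\lambda_1\cos2\pi x_1+\lambda_2\cos2\pi x_2$ with $\lambda_1\lambda_2\neq0$. Then $\inf_E L(E,\alpha,v)>0$ for all $\alpha$ in an open subset of $\T^2$ whose closure contains $\T\times\{0\}$.
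\end{thm}

If one only asks for positivity at almost every energy, no genericity of $v$ is needed. We say that $v$ \emph{has one frequency} if $v(x)=f(k\cdot x)$ for some $k\in\Z^d$ and $f:\T\to\R$.

\begin{thm}\label{every}
Let $v:\T^d\to\R$ be real analytic, and assume that it does not have one frequency. For every $\lambda$ outside a countable set there is a residual set of $\alpha\in\T^d$ for which $L(E,\alpha,\lambda v)>0$ at almost every $E$. For such $\alpha$ there is no ac spectrum, for any $x$. If $v$ is a trigonometric polynomial, this holds for every $\lambda\neq0$.
\end{thm}

Together with \cite{AFK}, which gives $(1)\Rightarrow(2)$ below, this is a rigidity statement: stable ac spectrum does determine the form of the potential.

\begin{cor}
For real analytic $v:\T^d\to\R$ the following are equivalent.
\begin{enumerate}
\item $v$ has one frequency.
\item For all small $\lambda$, there is ac spectrum for $\lambda v$ and every non-resonant $\alpha$.
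\item For uncountably many $\lambda$, there is ac spectrum for $\lambda v$ and a non-meager set of $\alpha$.
\end{enumerate}
\end{cor}

\begin{rem}
Since the sets of frequencies in Theorems \ref{generic}(1) and \ref{cosines} are open, the phenomenon is not confined to Liouville frequencies. The localization theorem of Bourgain and Goldstein (\cite{BG}, \cite[Chapter 10]{B05a}), whose proof is local in $\alpha$, applies on these sets. It gives, for each $x$ and almost every $\alpha$ in them, a basis of exponentially decaying eigenfunctions. So for generic $v$ and \emph{any} $\lambda\neq0$, every open set of frequencies contains a subset of positive measure with Anderson localization on the whole spectrum. This is compatible with \cite{E}, which shows that the total measure of these frequencies tends to zero with $\lambda$.
\end{rem}

\begin{rem}
We do not know whether the conclusion of Theorem \ref{generic}(1) holds for every $v$ that does not have one frequency, even for two cosines. We also do not know whether exceptional couplings really occur in Theorem \ref{every}. Finally, our results say nothing about the eigenfunctions on the ac spectrum that does exist for Diophantine frequency vectors.
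\end{rem}

\subsection{Further perspective}

In one frequency, Avila's global theory \cite{A15b} divides the spectrum into a subcritical, a critical and a supercritical part. Subcriticality, which is responsible for ac spectrum, is stable under perturbations of both the frequency and the potential. By Theorem \ref{generic}, for $d\geq2$ the supercritical regime fills the entire spectrum on an open and dense set of parameters. A theory of ac spectrum in several frequencies must therefore involve the arithmetic of $\alpha$, however small the potential is.

Several earlier results produce positive exponents by perturbation. Avila and Damanik \cite{AD} showed that generic \emph{continuous} sampling functions have no ac spectrum. Avila \cite{A11} proved density of positive exponents in all usual regularity classes, but at a given energy, and the cocycle obtained may be uniformly hyperbolic. For the skew-shift with small frequency, Bourgain \cite{B00} obtained positivity outside a set of energies of small measure. The closest precedent for positivity at \emph{all} energies is Avila's construction \cite{A09} of continuous limit-periodic potentials. We take from it the idea of shifting a periodic potential by constants until every energy has been in a gap.

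In the analytic category one cannot concatenate potentials at will. Moreover, a single energy with zero exponent is enough to ruin the conclusion of Theorem \ref{generic}. These are the two difficulties we have to address.

\subsection{Principles of construction}

A rational frequency $\beta$ gives a family of periodic potentials indexed by $x\in\T^d$. As in \cite{A15}, we view a nearby frequency $\beta+\omega/T$, with $\omega\in\Z^d$ and $T$ large, as a slow deformation along this family. In \cite{A15} the deformation keeps most energies inside the bands. We arrange instead that every energy is pushed out of them.

This is where the second frequency enters. We can give $\beta$ a very long period, so that the bands are very short, while a fixed function $k\cdot x$ stays constant along its orbits. The potential then moves the bands, as $k\cdot x$ varies, by much more than their length. If the gaps are open, each energy falls in a gap for some $x$.

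During the slow motion, solutions grow exponentially whenever the energy is in a gap. The growth at one crossing can be undone at the next, by resonant tunneling. In one frequency this must happen at some energies. With a second frequency there is a phase transverse to the motion, and we show that at any energy such cancellation occurs only for a superpolynomially small set of phases. For two cosines this follows by making the transverse phase complex, as in \cite{SS}. In general we use finitely many Fourier coefficients of $v$ as parameters (compare \cite{C}). A finite scale criterion then shows that the growth persists forever, provided that $\alpha$ is Diophantine with a constant polynomial in $1/T$.

The explicit model is the simplest, and we treat it first. The proof of Theorem \ref{every} uses only the motion of the bands, and comes last.

\section{Preliminaries}

We use the maximum norm $|\cdot|$ on $\Z^d$, $\R^d$ and $\C^d$, and the operator norm on matrices. The Lebesgue measure of a set $X$ is $|X|$. The space $\cA_h$ is separable, and trigonometric polynomials are dense in it.

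\subsection{Transfer matrices}

For $w\in\cA_h$, let
\[
A_n(z)=A(z+(n-1)\alpha)\cdots A(z),\qquad
A(z)=\begin{pmatrix}E-w(z)&-1\\1&0\end{pmatrix}.
\]
We write $A_n[\alpha]$ or $A_n[\alpha,E]$ when the parameters matter. Put
\[
u_n=\ln\|A_n\|\geq0,\qquad m_n=\int_{\T^d}u_n(x)\,dx,\qquad L(E,\alpha,w)=\lim_{n\to\infty}\frac{m_n}n .
\]
Let $H_n[\alpha,w,x]$ be the restriction of $H[\alpha,w,x]$ to $\{0,\dots,n-1\}$. Then $\det(E-H_n)$ is an entry of $A_n(x)$. The spectrum of an operator is denoted by $\sigma(\cdot)$.

The next result is due to Bourgain \cite{B05b} for fixed $w$, and to Powell \cite{P} in general.

\begin{known}\label{continuity}
The function $(E,\alpha,w)\mapsto L(E,\alpha,w)$ on $\R\times\T^d\times\cA_h$ is continuous at every point at which $\alpha$ is non-resonant.
\end{known}

If $|E-w|\geq3$ on $\T^d$, then $\|A_n\|\geq2^n$ and so $L\geq\ln2$. Only a compact set of energies therefore needs attention, and we obtain:

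\begin{lemma}\label{open}
Let $K\subset\R$ be compact and let $\alpha$ be non-resonant. Suppose that $L(E,\alpha,\lambda v)>0$ for all $E\in\R$ and $\lambda\in K$. Then $\inf_{\lambda\in K}\inf_E L(E,\alpha',\lambda v')>0$ for all $(\alpha',v')$ in a neighborhood of $(\alpha,v)$.
\end{lemma}

\subsection{Periodic case}\label{periodic}

We recall some Floquet theory (see \cite{DF}). Consider a real potential of period $q\geq3$, not necessarily minimal, with transfer matrix $M=M(E)$ over a period. Let $H^\pm$ be the $q\times q$ matrices with periodic and antiperiodic boundary conditions. Then
\be\label{floquet}
\det(E-H^\pm)=\tr M(E)\mp2 .
\ee
The spectrum is the union of $q$ compact intervals $B_1,\dots,B_q$, the bands, which have disjoint interiors and are listed from left to right. If $E$ lies in two bands we call it a \emph{closed gap}. This happens exactly when $M(E)=\pm\id$, and exactly when $E$ is a double eigenvalue of $H^+$ or $H^-$.

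The band $B_j$ is the range of the $j$-th eigenvalue of the Floquet matrix as the boundary phase $\theta$ runs over $[0,\pi]$. So its endpoints are $1$-Lipschitz functions of the potential, for the supremum norm. After the phase has been spread evenly over the $q$ bonds, the $\theta$-derivative of the Floquet matrix has norm at most $2/q$. Hence
\be\label{bandlength}
|B_j|\leq2\pi/q.
\ee

The Lyapunov exponent is $\frac1q\ln r(M)$, where $r$ denotes the spectral radius, and it vanishes exactly on the spectrum. It is the logarithmic potential of the density of states (the Thouless formula), and the density of states gives mass $1/q$ to each band. Since $r(M)$ is found by solving a quadratic equation,
\be\label{holder}
|\ln r(M)-\ln r(M')|\leq C\|M-M'\|^{1/2}
\ee
on bounded subsets of $\SL(2,\C)$.

\begin{lemma}\label{index}
Consider a continuous family of $q$-periodic potentials indexed by a connected set $Y$. Suppose that for every $y\in Y$ the energy $E$ is in the spectrum and is not a closed gap. Then there is $j$ such that $E\in B_j(y)$ for all $y\in Y$.
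\end{lemma}

\begin{proof}
The sets $\{y:E\in B_j(y)\}$ are closed, disjoint, and cover $Y$.
\end{proof}

\subsection{Products of matrices}

The following is a form of the four point inequality of hyperbolic geometry.

\begin{lemma}\label{ptolemy}
For $g_1,g_2,g_3\in\SL(2,\C)$,
\[
\|g_2g_1\|\,\|g_3g_2\|\leq\|g_1\|\,\|g_3\|+\|g_2\|\,\|g_3g_2g_1\|.
\]
\end{lemma}

\begin{proof}
Let $G_0=\id$ and $G_i=g_i\cdots g_1$. For unit vectors $y_0,\dots,y_3\in\C^2$, put $[ij]=\det(G_i^{-1}y_i,G_j^{-1}y_j)$. Then $|[ij]|\leq\|G_jG_i^{-1}\|$, with equality for a suitable choice of $y_i$ and $y_j$. Choose the vectors so that equality holds for $[02]$ and $[13]$, and use the identity $[02][13]=[01][23]+[03][12]$.
\end{proof}

It gives a version of the Avalanche Principle of Goldstein and Schlag \cite{GS}.

\begin{lemma}\label{chain}
Let $g_1,\dots,g_R\in\SL(2,\C)$ satisfy $\|g_{j+1}g_j\|\geq2\max(\|g_j\|,\|g_{j+1}\|)$ for $1\leq j<R$. Then
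\[
\|g_R\cdots g_1\|\geq\prod_{j=1}^{R-1}\frac{\|g_{j+1}g_j\|}{2\|g_j\|}.
\]
\end{lemma}

\begin{proof}
Let $P_0=1$ and $P_j=\|g_j\cdots g_1\|$, so that $P_1\geq P_0$. Suppose that $P_j\geq P_{j-1}$. Lemma \ref{ptolemy}, applied to $g_{j-1}\cdots g_1$, $g_j$ and $g_{j+1}$, gives
\[
\|g_j\|P_{j+1}\geq P_j\|g_{j+1}g_j\|-P_{j-1}\|g_{j+1}\|\geq\tfrac12P_j\|g_{j+1}g_j\|.
\]
In particular $P_{j+1}\geq P_j$, and the result follows by induction.
\end{proof}

\subsection{Passing to infinite scale}

For $0<\gamma\leq1$, let $\DC(\gamma)$ be the set of $\alpha\in\T^d$ such that $\dist(k\cdot\alpha,\Z)\geq\gamma|k|^{-d-1}$ for all $k\neq0$. Its complement has measure at most $C\gamma$. The next estimate is of the type introduced in \cite{GS}. We give a proof because we need the dependence on $\gamma$.

\begin{lemma}\label{finite}
Let $|E|+\|w\|_h\leq S$ and $\alpha\in\DC(\gamma)$. With $a=\frac1{8d+8}$ and $C=C(d,h,S)$, we have for every $n\geq1$
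\[
L(E,\alpha,w)\geq\frac{m_{2n}-m_n}n-C\gamma^{-1}n^{-a}.
\]
\end{lemma}

\begin{proof}
We first show that
\be\label{upper}
\sup_{\T^d}u_n\leq m_n+C\gamma^{-1}n^{1-a}.
\ee
The function $u_n$ is plurisubharmonic on $\{|\Im z|<h\}$, with values in $[0,Cn]$. So $y\mapsto\int u_n(x+iy)\,dx$ is convex, and is at most $m_n+Cn|y|$.

Let $\rho=\frac h2n^{-a}$. Convolve $u_n$ with a smooth probability density on $\C^d$ at scale $\rho$, supported in the polydisc of radius $\rho$ and radial in each variable. Call the restriction of the result to $\T^d$ by $f$. Then
\[
f\geq u_n,\qquad \hat f(0)\leq m_n+Cn\rho,\qquad|\hat f(k)|\leq Cn(\rho|k|)^{-2d-2}\quad(k\neq0).
\]
We also have $|u_n(x+\alpha)-u_n(x)|\leq C$. With $N=\lceil n^{1/2}\rceil$ we get
\[
u_n(x)\leq CN+\frac1N\sum_{j=0}^{N-1}f(x+j\alpha)\leq CN+\hat f(0)+\sum_{k\neq0}|\hat f(k)|\frac{|k|^{d+1}}{\gamma N}.
\]
The last sum is at most $C\gamma^{-1}n^{3/4}$, and (\ref{upper}) follows.

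Now apply Lemma \ref{ptolemy} to three consecutive transfer matrices of lengths $i,j,l$, with $i+j+l\leq4n$. Bound the right side by (\ref{upper}), take logarithms, and integrate over $x$. With $\epsilon_n=C\gamma^{-1}n^{1-a}$, this gives
\be\label{means}
m_{i+j}+m_{j+l}\leq\max(m_i+m_l,\ m_j+m_{i+j+l})+\epsilon_n .
\ee

Let $\Delta_n=m_{2n}-m_n$, and suppose that $\Delta_n>\epsilon_n$. For $(i,j,l)=(n,n,n)$, the inequality (\ref{means}) cannot hold with the first term of the maximum. Hence $m_{3n}\geq m_{2n}+\Delta_n-\epsilon_n$. In particular $m_{3n}>m_n+\epsilon_n$, which excludes the first term for $(i,j,l)=(2n,n,n)$. Hence $m_{4n}\geq m_{3n}+\Delta_n-\epsilon_n$. Altogether,
\[
\Delta_{2n}\geq2(\Delta_n-\epsilon_n).
\]

Let $\tau_n=\sum_{i\geq0}\epsilon_{2^in}/(2^in)\leq C\gamma^{-1}n^{-a}$. We have shown that if $\Delta_n/n-\tau_n$ is positive, then it does not decrease when $n$ is doubled. Since $\Delta_n/n-\tau_n\to L$, we get $L\geq\Delta_n/n-\tau_n$ in this case. In the other case the same inequality holds because $L\geq0$.
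\end{proof}

\section{Slow deformation}\label{slow}

Fix $\beta\in\T^d$ and $q\geq3$ with $q\beta=0$, vectors $\omega\in\Z^d$ and $\xi\in\R^d$, and $S>0$. We consider real $E$ and $w\in\cA_h$ with $|E|+\|w\|_h\leq S$. Constants, including those in $O(\cdot)$, may depend on fixed data, but never on $E$, $w$, $x$ or the large parameter $T$. Let
\[
\ell(x)=\frac1q\ln r(A_q[\beta](x)),\qquad\bar\ell(x)=\int_0^1\ell(x+s\omega)\,ds .
\]
By (\ref{holder}), both functions are uniformly $\frac12$-H\"older in $(x,E,w)$.

Let $T$ be a large multiple of $q$, put $\delta=T^{-1/20}$, and let $\alpha$ satisfy
\be\label{alpha}
|\alpha-\beta-\omega/T|\leq T^{-2}.
\ee
Unless indicated otherwise, $A_n$, $u_n$ and $m_n$ refer to the frequency $\alpha$.

For $n\in\{T,2T\}$, divide $\{0,\dots,n-1\}$ into intervals $J$ whose lengths are multiples of $q$ between $T^{1/2}$ and $3T^{1/2}$. Given $x\in\T^d$, let $x_J=x+(\min J)\,\omega/T$. Then
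\be\label{frozen}
x+j\alpha=x_J+j\beta+O(T^{-1/2})\quad(j\in J),\qquad
\sum_J|J|\,\ell(x_J)=n\bar\ell(x)+O(T^{3/4}).
\ee

\begin{lemma}\label{above}
Fix $C_1>0$. If $x\in\T^d$, $n\in\{T,2T\}$, and $z\in\C^d$, $E'\in\C$ satisfy $|z-x|+|E'-E|\leq C_1\delta^2$, then
\[
\ln\|A_n[\alpha,E'](z)\|\leq n\bar\ell(x)+C\delta T.
\]
\end{lemma}

\begin{proof}
By (\ref{frozen}), the transfer matrix across $J$ is a product of $|J|/q$ matrices of the form $M+O(\delta^2)$, where $M=A_q[\beta,E](x_J)$. Make $M$ upper triangular by a unitary conjugation, and then conjugate by $\mathrm{diag}(\delta,1)$. In the new coordinates each factor has norm at most $r(M)(1+C\delta)$. So the logarithm of the norm of the product is at most $|J|\ell(x_J)+C\delta|J|+\ln\delta^{-1}$. Now sum over $J$.
\end{proof}

The next proposition reduces our task to finding, near each $x$, one complex phase at which this upper bound is almost attained.

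\begin{prop}\label{criterion}
Fix $c_0,C_1,B>0$. The following holds for all sufficiently large $T$. Assume that $\alpha\in\DC(T^{-B})$ satisfies (\ref{alpha}), that $\bar\ell\geq c_0$ on $\T^d$, and that for every $x\in\T^d$ there is $\zeta_0\in\C$ with $|\zeta_0|\leq\delta^2$ and
\be\label{onepoint}
u_{2T}(x+\zeta_0\xi)\geq2T\bar\ell(x)-C_1\delta T\ln T .
\ee
Then $L(E,\alpha,w)\geq c_0/2$.
\end{prop}

\begin{proof}
We use Cartan's estimate \cite[Lecture 11]{L} in the following form. Let $p$ be holomorphic near $\{|\zeta-\zeta_0|\leq2e\rho\}$, with $p(\zeta_0)\neq0$ and $\ln|p|\leq\ln|p(\zeta_0)|+D$ on this disc. Then, for $t\geq1$, we have $\ln|p|\geq\ln|p(\zeta_0)|-tD$ on $\{|\zeta-\zeta_0|\leq\rho\}$, outside a union of discs whose radii add up to at most $C\rho e^{-t}$.

Let
\[
\cB=\{x\in\T^d:u_{2T}(x)<2T\bar\ell(x)-T^{49/50}\}.
\]
Given $x$, let $p(\zeta)$ be the entry of $A_{2T}(x+\zeta\xi)$ that is largest at $\zeta_0$. By (\ref{onepoint}) and Lemma \ref{above}, Cartan's estimate applies with $\rho=2\delta^2$ and $D=C\delta T\ln T$. Take $t=T^{1/50}$, so that $tD=o(T^{49/50})$. For $s\in[0,\delta^2]$ we have $|\bar\ell(x+s\xi)-\bar\ell(x)|\leq C\delta$. Hence the set of $s\in[0,\delta^2]$ with $x+s\xi\in\cB$ has measure at most $C\delta^2e^{-t}$. Integrating over $x$,
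\be\label{bad}
|\cB|\leq C\exp(-T^{1/50}).
\ee

Let $x^j=x+(j-1)T\alpha$ and $g_j=A_T(x^j)$. Since $T\beta+\omega=0$ in $\T^d$, (\ref{alpha}) gives $|x^{j+1}-x^j|\leq1/T$. By Lemma \ref{above}, both $\ln\|g_j\|$ and $\ln\|g_{j+1}\|$ are at most $T\bar\ell(x^j)+C\delta T$. As $g_{j+1}g_j=A_{2T}(x^j)$, it follows that for $x^j\notin\cB$
\[
\ln\frac{\|g_{j+1}g_j\|}{2\max(\|g_j\|,\|g_{j+1}\|)}\geq T\bar\ell(x^j)-2T^{49/50}>0 .
\]
By Lemma \ref{chain}, outside a set of $x$ of measure at most $R|\cB|$ we have
\[
u_{RT}(x)\geq\sum_{j=1}^{R-1}\bigl(T\bar\ell(x^j)-2T^{49/50}\bigr).
\]

Let $\ell_*=\int\bar\ell\,dx\geq c_0$. Fix an integer $B'>B/a$, with $a$ as in Lemma \ref{finite}, and let $R$ be $T^{B'}$ or $2T^{B'}$. Then $R|\cB|\to0$ by (\ref{bad}), and integration gives $m_{RT}\geq RT(\ell_*-o(1))$ as $T\to\infty$. On the other hand, $m_{RT}\leq Rm_T\leq RT(\ell_*+o(1))$ by Lemma \ref{above}. So for $n=T^{B'+1}$ we have $m_{2n}-m_n=n(\ell_*+o(1))$. Lemma \ref{finite} now gives
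\[
L\geq\ell_*-o(1)-CT^Bn^{-a}=\ell_*-o(1).\qedhere
\]
\end{proof}

\begin{rem}\label{existence}
Suitable frequencies exist. Given $b\geq2$, let $B=bd+1$. For large $T$, the cube $\{|\alpha-\beta-\omega/T|\leq T^{-b}\}$ has larger measure than the complement of $\DC(T^{-B})$, so it meets $\DC(T^{-B})$.
\end{rem}

\section{Two cosines}

We keep the notation of Section \ref{slow}. Our first way of checking (\ref{onepoint}) applies when a complex phase makes the periodic transfer matrices hyperbolic along the whole deformation.

\begin{lemma}\label{cone}
Fix $c_1,C_1>0$. Let $x\in\T^d$ and $z\in\C^d$ satisfy $|z-x|\leq C_1\delta^2$, and put $M(s)=A_q[\beta](z+s\omega)$. If $T$ is large and $|\Im\tr M(s)|\geq c_1\delta^4$ for all real $s$, then
\[
u_{2T}(z)\geq2T\bar\ell(x)-C\delta T.
\]
\end{lemma}

\begin{proof}
Let $\mu(s)$ be the eigenvalue of $M(s)$ of larger modulus. Then
\[
|\mu-\mu^{-1}|\geq|\mu|-|\mu|^{-1}\geq|\Im\tr M|\geq c_1\delta^4 .
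\]
Hence the spectral projection $\Pi=(M-\mu^{-1})/(\mu-\mu^{-1})$ satisfies $\|\Pi\|\leq C\delta^{-4}$ and $\|\frac d{ds}\Pi\|\leq C\delta^{-12}$.

Use the subscript $j$ for values at $s=jq/T$. By (\ref{alpha}), $A_{2T}(z)$ is the product of matrices $G_j=M_j+O(1/T)$, $0\leq j<2T/q$. Since $\delta^{-12}/T=\delta^8$,
\[
\Pi_{j+1}G_j=\mu_j\Pi_j+O(\delta^8),\qquad(\id-\Pi_{j+1})G_j=\mu_j^{-1}(\id-\Pi_j)+O(\delta^8).
\]
The errors are much smaller than $|\mu_j|-|\mu_j|^{-1}$. So $G_j$ maps the cone $\{y:\|y-\Pi_jy\|\leq\|\Pi_jy\|\}$ into the next one, and on this cone
\[
\|\Pi_{j+1}G_jy\|\geq|\mu_j|(1-C\delta^8)\|\Pi_jy\|.
\]
Starting from a unit vector in the range of $\Pi_0$, we get $u_{2T}(z)\geq\sum_j\ln|\mu_j|-C\delta T$. Finally, $\ln|\mu_j|\geq q\ell(x+jq\omega/T)-C\delta$ by (\ref{holder}), and the sum of the terms $q\ell(x+jq\omega/T)$ is $2T\bar\ell(x)+O(T^{1/2})$.
\end{proof}

We need two classical facts about the potential $n\mapsto\lambda_1\cos2\pi(x_1+np/q)$, where $\lambda_1\neq0$, $\gcd(p,q)=1$ and $q\geq3$ is odd. First, it has no closed gap, for any $x_1$ \cite{vM,CEY}. Second, the trace over a period is given by Chambers' formula $\Delta(E)+\kappa\cos2\pi qx_1$, where $\Delta$ is a real polynomial and $\kappa$ is a non-zero real constant.

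\medskip
\noindent{\it Proof of Theorem \ref{cosines}.}
Let $q\geq3$ be odd with $q>\pi/|\lambda_2|$, and let $\gcd(p,q)=1$. The points $\beta=(p/q,0)$ obtained in this way are dense in $\T\times\{0\}$. Let $\omega=(0,1)$ and $\xi=(1,0)$, and let $E$ range over the compact interval $|E|\leq|\lambda_1|+|\lambda_2|+3$.

At frequency $\beta$, the second cosine is constant along orbits, so it only shifts the energy. For each $x_1$ the bands of the first cosine are disjoint, and by (\ref{bandlength}) they are shorter than $2|\lambda_2|$. So $E-\lambda_2\cos2\pi x_2$ lies outside all of them for some $x_2$. Thus $\bar\ell(x)>0$ for all $x$ and $E$. By compactness, $\bar\ell\geq c_0>0$.

Given $x$, choose $t\in[0,\delta^2/2]$ with $|\sin2\pi q(x_1+t)|\geq c\delta^2$, and let $\zeta_0=t+i\delta^2/2$. By Chambers' formula,
\[
\tr A_q[\beta](x+\zeta_0\xi+s\omega)=\Delta\bigl(E-\lambda_2\cos2\pi(x_2+s)\bigr)+\kappa\cos2\pi q(x_1+\zeta_0).
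\]
The first term is real. The imaginary part of the second has modulus at least $c\delta^4$. So Lemma \ref{cone} gives (\ref{onepoint}).

By Proposition \ref{criterion} and Remark \ref{existence}, there are non-resonant $\alpha$ arbitrarily close to $\beta$ with $L(E,\alpha,v)>0$ for all $E$. The theorem follows from Lemma \ref{open}.
\qed

\section{Generic potentials: all energies}

In this section $d\geq2$, and $K\subset\R\setminus\{0\}$ is compact.

\subsection{Construction of periodic potentials}

\begin{lemma}\label{sweep}
Pairs $(\beta,v_1)$ with the following property are dense in $\T^d\times\cA_h$. The vector $\beta$ is rational, and for every $\lambda\in K$ and $E\in\R$ there is $x\in\T^d$ such that $E\notin\sigma(H[\beta,\lambda v_1,x])$.
\end{lemma}

\begin{proof}
It is enough to approximate a pair $(\alpha_0,v_0)$ in which $v_0$ is a trigonometric polynomial, $q_0\alpha_0=0$ for a prime $q_0$, and the first coordinate of $\alpha_0$ is non-zero. Let $Q\neq q_0$ be a large prime. Define $\beta$ by replacing the second coordinate of $\alpha_0$ with a nearest non-zero multiple of $1/Q$. Then $\beta$ has order $q=q_0Q$, and so do $\beta_1+\beta_2$ and $\beta_1-\beta_2$ in $\T$. Functions of $q_0x_1$ are constant along the orbits of $\beta$.

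\smallskip
\emph{Step 1: moving the bands.}
Let $y^i=(\frac i{4q_0},0,\dots,0)$ for $0\leq i\leq3$. For $t\in\R^3$, let $\phi_t$ be the linear combination of $\cos2\pi\theta$, $\sin2\pi\theta$ and $\cos4\pi\theta$ such that $\phi_t(i/4)-\phi_t(0)=t_i$ for $i=1,2,3$. Fix a small $\eta>0$, independent of $Q$. For $|t|\leq\eta$, the function $v_0(x)+\phi_t(q_0x_1)$ is close to $v_0$ in $\cA_h$.

Let $b_j^i(\lambda)$ be the left endpoint of the $j$-th band of $H[\beta,\lambda v_0,y^i]$. It is Lipschitz in $\lambda$, uniformly in $Q$. Adding $\phi_t(q_0x_1)$ to $v_0$ translates this band by $\lambda\phi_t(i/4)$. Call $t$ bad if for some $j$ and some $\lambda\in K$
\[
|b_j^i(\lambda)-b_j^0(\lambda)+\lambda t_i|\leq10/q\qquad\text{for }i=1,2,3.
\]
Replacing $\lambda$ by a point of a $\frac1q$-net in $K$, we see that the bad $t$ are covered by $Cq^2$ cubes of side $C/q$, with $C$ independent of $Q$. So for large $Q$ there is a $t$ with $|t|\leq\eta$ that is not bad. Fix such $Q$ and $t$.

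Let $N$ be prime to $q$, and larger than $|k_1|+|k_2|$ for every Fourier mode $k$ of $v_0(x)+\phi_t(q_0x_1)$. For very small $s>0$, put
\[
v_1(x)=v_0(x)+\phi_t(q_0x_1)+s(\cos2\pi Nx_1+\cos2\pi Nx_2).
\]
By (\ref{bandlength}) and the choice of $t$, the bands $B_j(x)$ of $H[\beta,\lambda v_1,x]$ satisfy
\be\label{disjoint}
\bigcap_{i=0}^3B_j(y^i)=\emptyset\qquad\text{for all }j\text{ and all }\lambda\in K.
\ee

\smallskip
\emph{Step 2: closed gaps are rare.}
Fix $\lambda\in K$ and $E\in\R$. We restrict $x$ to $\T^2\times\{0\}$, and use the variables $z_i=e^{2\pi ix_i}$, $i=1,2$. The values $V_j=\lambda v_1(x+j\beta)$ are Laurent polynomials in $(z_1,z_2)$. So
\[
X=\{(z_1,z_2)\in(\C\setminus\{0\})^2:A_q[\beta]=\pm\id\}
\]
is an algebraic set. We claim that it is compact, and hence finite.

Let $R$ be the largest of the numbers $|z_1|^{\pm1}$ and $|z_2|^{\pm1}$. Of the monomials $z_i^{N}$ and $z_i^{-N}$, let $Z_i$ be one of modulus at least $1$. By the choice of $N$,
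\[
|V_j|=\tfrac12|\lambda|s\,|\rho^jZ_1+Z_2|+O(R^{N-1}),\qquad\max(|Z_1|,|Z_2|)=R^N,
\]
where $\rho=e^{2\pi iN(\pm\beta_1\pm\beta_2)}$ is a primitive $q$-th root of unity. If $|\rho^jZ_1+Z_2|\leq cR^N$ for two residues $j$ modulo $q$, then subtracting gives $|Z_1|,|Z_2|\leq CcR^N$. This is impossible for small $c=c(q)$. Hence for large $R$ there is $j_0$ such that $|E-V_j|>2$ for all $j\not\equiv j_0\pmod q$.

Consider the solution of $\psi_{j+1}+\psi_{j-1}=(E-V_j)\psi_j$ with $\psi_{j_0}=0$ and $\psi_{j_0+1}=1$. Its modulus increases on $[j_0,j_0+q]$, so $\psi_{j_0+q}\neq0$. Therefore $A_q[\beta]\neq\pm\id$, which proves the claim.

\smallskip
\emph{Step 3: conclusion.}
Suppose that $E\in\sigma(H[\beta,\lambda v_1,x])$ for all $x$. By Step 2, the set of $x\in\T^2\times\{0\}$ for which $E$ is not a closed gap has finite complement, so it is connected and dense. By Lemma \ref{index} and continuity, there is $j$ such that $E\in B_j(x)$ for all $x\in\T^2\times\{0\}$. This contradicts (\ref{disjoint}).
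\end{proof}

\subsection{Ruling out cancellation}

We return to the setting of Section \ref{slow}. Our second way of checking (\ref{onepoint}) says that growth can only be lost very close to an eigenvalue of the finite block.

\begin{lemma}\label{determinant}
Fix $b>0$. If $x\in\T^d$ and $\dist(E,\sigma(H_{2T}[\alpha,w,x]))\geq T^{-b}$, then
\[
u_{2T}(x)\geq2T\bar\ell(x)-C\delta T\ln T .
\]
\end{lemma}

\begin{proof}
Write $H_{2T}=H_{2T}[\alpha,w,x]$, $P(E')=\det(E'-H_{2T})$ and $\eta=\delta^2$. We first show that
\be\label{complexenergy}
\ln|P(E+i\eta)|\geq2T\bar\ell(x)-C\delta T.
\ee
For each interval $J$ in (\ref{frozen}), let $H_J^\pm$ be the matrices on $J$ with potential $j\mapsto w(x_J+j\beta)$ and periodic or antiperiodic boundary conditions. Let $M$ be the $(|J|/q)$-th power of $A_q[\beta,E+i\eta](x_J)$. Then
\[
\max_\pm|\tr M\mp2|\geq\max(|\tr M|,2)\geq\max(r(M)-1,2)\geq\tfrac23r(M).
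\]
By (\ref{floquet}) and (\ref{holder}), one of the two matrices, call it $H_J$, satisfies
\[
\ln|\det(E+i\eta-H_J)|\geq|J|(\ell(x_J)-C\delta)-1 .
\]

By (\ref{frozen}), $H_{2T}-\bigoplus_JH_J$ is the sum of two real symmetric matrices, one of rank $O(T^{1/2})$ and one of norm $O(T^{-1/2})$. The function $f(t)=\ln|E+i\eta-t|$ has Lipschitz constant at most $1/\eta$, and total variation $O(\ln T)$ on a fixed interval containing the spectra. By eigenvalue interlacing and the min-max principle,
\[
\Bigl|\tr f(H_{2T})-\sum_J\tr f(H_J)\Bigr|\leq CT^{1/2}\ln T+CT^{1/2}/\eta\leq C\delta T.
\]
Together with (\ref{frozen}), this proves (\ref{complexenergy}).

Let $s_1,\dots,s_{2T}\geq T^{-b}$ be the distances from $E$ to the eigenvalues of $H_{2T}$. Considering the cases $s_i\geq\eta$ and $s_i<\eta$ separately, we see that
\[
\ln\frac{s_i^2+\eta^2}{s_i^2}\leq C\ln T\cdot\ln\frac{s_i^2+4\eta^2}{s_i^2+\eta^2}.
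\]
Summing over $i$,
\[
\ln\frac{|P(E+i\eta)|}{|P(E)|}\leq C\ln T\cdot\ln\frac{|P(E+2i\eta)|}{|P(E+i\eta)|}\leq C\delta T\ln T .
\]
The last step uses (\ref{complexenergy}), and Lemma \ref{above} with $E'=E+2i\eta$. Since $u_{2T}(x)\geq\ln|P(E)|$, the result follows from (\ref{complexenergy}).
\end{proof}

It remains to keep the eigenvalues away from $E$, for all $E$ at once. We do this by a further small change of the potential.

\begin{lemma}\label{wegner}
Let $v_1\in\cA_h$, and let $I\subset\R$ be a compact interval. Let $k\in\Z^d$ satisfy $k\cdot\beta\in\Z$, $k\cdot\omega=0$ and $k\cdot\xi=1$. Put $m=d+3$ and $b=m^2+1$, and let $\Phi$ be a ball in the space of real trigonometric polynomials on $\T$ of degree at most $m$.

For every large $T$ there is $\phi\in\Phi$ such that $v(x)=v_1(x)+\phi(k\cdot x)$ has the following property. For all $(E,\lambda,x)\in I\times K\times\T^d$ there is $s\in[0,\delta^2]$ with
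\be\label{far}
\dist\bigl(E,\sigma(H_{2T}[\beta+\omega/T,\lambda v,x+s\xi])\bigr)\geq2T^{-b}.
\ee
\end{lemma}

\begin{proof}
The function $\phi(k\cdot x)$ is constant along the orbits of $\beta+\omega/T$. So the spectrum in (\ref{far}) is a set of at most $2T$ points that does not depend on $\phi$, translated by $\lambda\phi(k\cdot x+s)$.

Choose $\phi$ uniformly at random in $\Phi$, and let $s_i=i\delta^2/m$ for $1\leq i\leq m$. Fix $(E,\lambda,x)$, and consider the linear map
\[
\phi\mapsto(\phi(k\cdot x+s_i))_{i=1}^m\in\R^m .
\]
The nodes are at least $1/T$ apart. Real parts of the Lagrange interpolation polynomials in $e^{2\pi i\theta}$ therefore give a right inverse of norm at most $CT^{m-1}$. Hence the random vector on the right has density at most $CT^{m(m-1)}$.

Fix a large constant $C_2$. Consider the event that the distance in (\ref{far}) is less than $C_2T^{-b}$ for each of $s=s_1,\dots,s_m$. It confines the random vector to a set of measure at most $(CT^{1-b})^m$. So its probability is at most $CT^{m^2-mb}$.

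Let $(E,\lambda,x)$ run over a $T^{-b}$-net in $I\times K\times\T^d$ with at most $CT^{b(d+2)}=CT^{b(m-1)}$ points. The probability that the event occurs at some point of the net is at most $CT^{m^2-b}=C/T$. So for large $T$ there is a $\phi$ for which it occurs at no point of the net. The distance in (\ref{far}) is Lipschitz in $(E,\lambda,x)$, uniformly in $T$, $s$ and $\phi\in\Phi$. If $C_2$ was chosen large enough, (\ref{far}) follows for all $(E,\lambda,x)$.
\end{proof}

\subsection{Passing to open sets}\

\medskip
\noindent{\it Proof of Theorem \ref{generic}.}
Let $\cU$ be the interior of the set of $(\alpha,v)$ for which $\inf_{\lambda\in K}\inf_EL(E,\alpha,\lambda v)>0$. We must show that every pair $(\beta,v_1)$ given by Lemma \ref{sweep} lies in the closure of $\cU$. Fix $q\geq3$ with $q\beta=0$. Let $I$ be a compact interval such that $|E-\lambda v|\geq3$ on $\T^d$ whenever $E\notin I$, $\lambda\in K$ and $\|v-v_1\|_h\leq1$.

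For each $(E,\lambda)\in I\times K$, the function $\ell$ associated with $E$ and $\lambda v_1$ is positive somewhere. By compactness and uniform continuity, there are $c_1>0$ and $0<\rho<1/2$ with the following property. If $(E,\lambda)\in I\times K$ and $\|v-v_1\|_h\leq\rho$, then the function $\ell$ associated with $E$ and $\lambda v$ is at least $c_1$ on some ball of radius $\rho$.

Let $\omega=(1,N,\dots,N^{d-1})$, with $N$ so large that every closed curve $\{x+s\omega\}_{s\in[0,1]}$ is $\rho/2$-dense in $\T^d$. Then there is $c_0>0$ such that $\bar\ell\geq c_0$ on $\T^d$ for all these $E$, $\lambda$ and $v$.

Let $k=q(N,-1,0,\dots,0)$, so that $k\cdot\omega=0$ and $k\cdot\beta\in\Z$, and choose $\xi$ with $k\cdot\xi=1$. Let $0<\epsilon<\rho$. Take a ball $\Phi$ centered at $0$, so small that $\|\phi(k\cdot x)\|_h\leq\epsilon$ for all $\phi\in\Phi$. For large $T$, let $v$ be given by Lemma \ref{wegner}. By Remark \ref{existence} there is $\alpha\in\DC(T^{-B})$, with $B$ independent of $T$, such that
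\[
|\alpha-\beta-\omega/T|\leq T^{-b-2}.
\]

Replacing $\beta+\omega/T$ by $\alpha$ changes $H_{2T}$ by $O(T^{-b-1})$. So for all $(E,\lambda,x)\in I\times K\times\T^d$ there is $s\in[0,\delta^2]$ such that Lemma \ref{determinant} applies at $x+s\xi$. Since $|\bar\ell(x+s\xi)-\bar\ell(x)|\leq C\delta$, this gives (\ref{onepoint}) with $\zeta_0=s$. By Proposition \ref{criterion}, if $T$ is large then
\[
L(E,\alpha,\lambda v)\geq c_0/2\qquad\text{for all }(E,\lambda)\in I\times K .
\]
By Lemma \ref{open}, $(\alpha,v)\in\cU$. As $\epsilon$ and $1/T$ can be taken arbitrarily small, $(\beta,v_1)$ is in the closure of $\cU$.

For the last part of the theorem, let $\cU_n$ be the set obtained for $K=\{1/n\leq|\lambda|\leq n\}$. By the Kuratowski--Ulam Theorem, there is a residual set of $v$ for which each of the open sets $\{\alpha:(\alpha,v)\in\cU_n\}$ is dense. This gives (1), and their intersection gives (2).
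\qed

\section{Arbitrary potentials: almost all energies}

We now fix a real analytic $v$ that does not have one frequency. We may no longer perturb it, so both the motion of the bands and the open gaps have to come from $v$ itself. For given $\lambda$, write
\[
Z(\alpha)=\{E:L(E,\alpha,\lambda v)=0\}.
\]
These sets lie in a fixed compact interval $I$. If $\alpha$ is rational, then $Z(\alpha)=\bigcap_x\sigma(H[\alpha,\lambda v,x])$. Let
\[
\mu_n(\alpha,x)=\langle\delta_0,H[\alpha,\lambda v,x]^n\delta_0\rangle .
\]
This is a polynomial in finitely many of the values $\lambda v(x+j\alpha)$, so it is real analytic in $(\alpha,x)$.

\subsection{Semicontinuity}

The following is the analogue, for the frequency, of a lemma of Avila and Damanik \cite{AD}.

\begin{lemma}\label{usc}
The function $\alpha\mapsto|Z(\alpha)|$ is upper semicontinuous on $\T^d$.
\end{lemma}

\begin{proof}
The density of states $\nu_\alpha$, averaged over $x$, has moments $\int\mu_n(\alpha,x)\,dx$. So it depends weakly continuously on $\alpha$. The map $t\mapsto\ln|\cdot-t|$ is continuous with values in $L^1(I)$. By the Thouless formula, $L_\alpha=L(\cdot,\alpha,\lambda v)$ therefore depends continuously on $\alpha$ in $L^1(I)$. For every $\eta>0$,
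\[
|Z(\alpha')|\leq|\{E\in I:L_\alpha(E)\leq\eta\}|+\eta^{-1}\|L_{\alpha'}-L_\alpha\|_{L^1(I)} .
\]
Let $\alpha'\to\alpha$, and then let $\eta\to0$.
\end{proof}

\subsection{Resonances and gaps}

\begin{lemma}\label{directions}
There are infinitely many primitive $k\in\Z^d$ such that $\widehat{v^n}(mk)\neq0$ for some integers $m\neq0$ and $n\geq1$.
\end{lemma}

\begin{proof}
Otherwise the Fourier coefficients of all powers of $v$ are supported in a finite union $\Z k^1\cup\dots\cup\Z k^r$. Since $v$ is not a function of $k^i\cdot x$, there is $\xi_i\perp k^i$ with $\partial_{\xi_i}v\not\equiv0$. The operator $\partial_{\xi_1}\cdots\partial_{\xi_r}$ annihilates every polynomial in $v$. Apply it to $(v-v(x))^r$ and evaluate at $x$. This gives $r!\prod_i\partial_{\xi_i}v(x)=0$ for every $x$, which is impossible for non-zero analytic factors.
\end{proof}

Let $\beta$ have prime order $q\geq3$. Let $D_\beta(x,\lambda)$ be the product of the discriminants of the characteristic polynomials of $H^+$ and $H^-$, for the potential $j\mapsto\lambda v(x+j\beta)$. It is analytic in $x$ and polynomial in $\lambda$. For real $x$ and $\lambda$, it vanishes exactly when there is a closed gap.

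\begin{lemma}\label{gaps}
Suppose that $\hat v(k^0)\neq0$ and $k^0\cdot\beta\notin\Z$. Then $D_\beta(\cdot,\lambda)\not\equiv0$ for all but finitely many $\lambda$. If $v$ is a trigonometric polynomial and $k^0$ is a vertex of the convex hull of the support of $\hat v$, this holds for all $\lambda\neq0$.
\end{lemma}

\begin{proof}
By Gershgorin's Theorem, $D_\beta(x,\lambda)\neq0$ if the numbers $\lambda v(x+j\beta)$, $0\leq j<q$, are at mutual distances greater than $4$. This applies to complex $x$ as well.

The numbers $e^{2\pi ijk^0\cdot\beta}$, $0\leq j<q$, are distinct. So the analytic functions $v(\cdot+j\beta)$ are distinct, and they take distinct values at some real $x$. For this $x$ the polynomial $D_\beta(x,\cdot)$ is non-zero at large $\lambda$, which proves the first statement.

For the second, choose $y\in\R^d$ such that $k^0$ is the unique maximizer of $k\cdot y$ on the support of $\hat v$. The support is symmetric, so $k^0\cdot y>0$. As $s\to+\infty$,
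\[
v(j\beta-isy)=\hat v(k^0)e^{2\pi sk^0\cdot y}\bigl(e^{2\pi ijk^0\cdot\beta}+o(1)\bigr).
\]
So for each $\lambda\neq0$ the entire function $D_\beta(\cdot,\lambda)$ is non-zero, and it cannot vanish identically on $\T^d$.
\end{proof}

\noindent{\it Proof of Theorem \ref{every}.}
We exclude $\lambda=0$, and the finitely many $\lambda$ given by the first part of Lemma \ref{gaps} for each $\beta$ to which it applies. If $v$ is a trigonometric polynomial we exclude only $\lambda=0$. Fix any other $\lambda$.

Let $U\subset\T^d$ be open and non-empty, and let $\epsilon>0$. We will find $\alpha\in U$ with $|Z(\alpha)|<\epsilon$. By Lemma \ref{usc}, the set $\{\alpha:|Z(\alpha)|<\epsilon\}$ is then open and dense for every $\epsilon$. Intersecting these sets with each other and with the residual set of non-resonant $\alpha$ proves the theorem.

\smallskip
\emph{Step 1: choice of a resonance.}
For primitive $k$, the set $\Gamma=\{\alpha:k\cdot\alpha\in\Z\}$ is a connected torus of dimension $d-1\geq1$ that contains $0$. It meets $U$ if $|k|$ is large. Take such a $k$ from Lemma \ref{directions}, with the corresponding $m$, and let $n$ be minimal with $\widehat{v^n}(mk)\neq0$. The function
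\[
c(\alpha)=\int_{\T^d}\mu_n(\alpha,x)e^{-2\pi imk\cdot x}\,dx
\]
is real analytic. Since $\mu_n(0,x)$ is a monic polynomial of degree $n$ in $\lambda v(x)$, we have $c(0)=\lambda^n\widehat{v^n}(mk)\neq0$. So $c$ does not vanish identically on any open subset of $\Gamma$.

Choose $k^0\notin\Z k$ in the support of $\hat v$. If $v$ is a trigonometric polynomial, choose it to be a vertex of the convex hull of the support. This is possible because $v$ does not have one frequency. There are $c_0>0$ and a non-empty relatively open set $W\subset\Gamma\cap U$ on which $|c(\alpha)|\geq c_0$ and $k^0\cdot\alpha\notin\Z$. For every large prime $q$, the set $W$ contains a point $\beta_q$ of order $q$.

\smallskip
\emph{Step 2: comparison of two phases.}
Let $\nu_x$ be the density of states of the periodic operator $H[\beta_q,\lambda v,x]$. Its $n$-th moment is
\[
f(x)=\frac1q\sum_{j=0}^{q-1}\mu_n(\beta_q,x+j\beta_q).
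\]
Since $k\cdot\beta_q\in\Z$, we have $\hat f(mk)=c(\beta_q)$. So the oscillation of $f$ is at least $c_0$. By Lemma \ref{gaps}, we can choose $x$ and $x'$ with $D_{\beta_q}(x,\lambda)\neq0$ and $|f(x)-f(x')|\geq c_0/2$. Let
\[
g_q(t)=\nu_x(-\infty,t]-\nu_{x'}(-\infty,t].
\]
Then $|g_q|\leq1$, the support of $g_q$ lies in a fixed compact interval, and
\be\label{moment}
\Bigl|\,n\int t^{n-1}g_q(t)\,dt\Bigr|\geq c_0/2 .
\ee

On a segment joining $x$ to $x'$, the analytic function $D_{\beta_q}(\cdot,\lambda)$ has finitely many zeros. So only finitely many energies are closed gaps at some point of the segment. By Lemma \ref{index}, every other $E\in Z(\beta_q)$ lies in bands with the same index at $x$ and at $x'$. For these energies $|g_q(E)|\leq1/q$, and the Lyapunov exponents at $x$ and $x'$ both vanish.

\smallskip
\emph{Step 3: conclusion.}
For $\Im z>0$, let
\[
F_q(z)=\int\ln(z-t)\,d(\nu_x-\nu_{x'})(t)=\int\frac{g_q(t)}{z-t}\,dt .
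\]
These functions are bounded in the Hardy space $H^2$ of the upper half-plane. On the real line, the imaginary part of $F_q$ is $-\pi g_q$. By the Thouless formula, its real part is the difference of the two Lyapunov exponents. So $|F_q|\leq\pi/q$ almost everywhere on $Z(\beta_q)$. If $p_z$ denotes harmonic measure at $z$, Jensen's inequality gives
\[
\ln|F_q(z)|\leq\int\ln|F_q|\,dp_z\leq p_z(Z(\beta_q))\ln\frac\pi q+C(z).
\]

Suppose that $|Z(\beta_q)|\geq\epsilon$ for all large primes $q$. Since $Z(\beta_q)\subset I$, it follows that $F_q(z)\to0$ for every $z$. Every weak limit of $g_q$ in $L^2$ then has zero Cauchy transform in the upper half-plane, and being real it vanishes. This contradicts (\ref{moment}). Hence $|Z(\beta_q)|<\epsilon$ for some $\beta_q\in U$.
\qed

\end{document}
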